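\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Car}{\mathsf C}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\title[Subadditivity over non-uniruled bases]{Subadditivity of numerical Kodaira dimension over non-uniruled bases in positive characteristic}
\author{Claude}
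\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every positive characteristic, we prove that the numerical Kodaira dimension is subadditive for separable fibrations over an arbitrary non-uniruled base, provided that the generic fibre has a regular minimal model. This covers all separable fibrations of relative dimension at most two. The geometric generic fibre may be non-normal, and resolution of singularities is not assumed.
\end{abstract}
\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic $p>0$. By a \emph{fibration} we mean a morphism $f\colon X\to Y$ of normal projective varieties with $f_*\OO_X=\OO_Y$. Its generic fibre is denoted by $X_\eta$.

Iitaka predicted that the Kodaira dimension is subadditive in complex fibrations, and a proof has recently appeared in \cite{Ope26}. Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ} showed that the inequality fails in every positive characteristic. Their examples have singular geometric generic fibre and uniruled base, and they suggested that excluding uniruled bases should be enough to restore it.

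\begin{ques}[{\cite[\S1.2]{CEKZ}}]\label{ques}
Let $f\colon X\to Y$ be a fibration such that $Y$ is not uniruled. Is it true that $\kappa(X)\ge\kappa(Y)+\kappa(X_\eta)$?
\end{ques}

Our main result is this inequality for Nakayama's numerical Kodaira dimension $\kappa_\sigma$ (Definition~\ref{def:kappa}), which the abundance conjecture predicts to be equal to $\kappa$. We say that $X_\eta$ \emph{has a regular minimal model} if it is birational over $k(Y)$ to a regular projective variety with nef canonical divisor. This model need not be smooth over $k(Y)$.

\begin{thm}\label{thm:main}
Let $f\colon X\to Y$ be a fibration such that $Y$ is not uniruled and $X_\eta$ has a regular minimal model. Then $\kappa_\sigma(X)\ge\kappa_\sigma(X_\eta)$. If $f$ is separable, then
\begin{equation}\label{eq:main}
\kappa_\sigma(X)\ge\kappa_\sigma(Y)+\kappa_\sigma(X_\eta).
\end{equation}
\end{thm}

\begin{cor}\label{cor:main}
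Let $f\colon X\to Y$ be a separable fibration such that $Y$ is not uniruled. Assume that $\dim X_\eta\le2$, or that $X_\eta$ has a regular minimal model. Then \eqref{eq:main} holds. Moreover, Question~\ref{ques} has a positive answer in each of the following cases:
\begin{enumerate}
\item $\kappa(X)=\kappa_\sigma(X)$, for instance if $X$ has a good minimal model;
\item $Y$ and $X_\eta$ are of general type;
\item $\dim X=3$ and $p>42$.
\end{enumerate}
\end{cor}

The usual route to such inequalities is the weak positivity of $K_{X/Y}$, which is false here even for surfaces (Remark~\ref{rem:sharp}). We show that a fixed fraction of $f^*K_Y$ can nevertheless be subtracted from $K_X$. A $\Q$-divisor on $X$ is \emph{semiample along $X_\eta$} if its stable base locus does not meet $X_\eta$.

\begin{thm}\label{thm:pos}
Let $f\colon X\to Y$ be a fibration of relative dimension $r\geq1$ such that $Y$ is not uniruled and $F=X_\eta$ is regular with $K_F$ nef. Let $A$ be any ample $\Q$-divisor on $X$.
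\begin{enumerate}
\item $K_X+A$ is semiample along $F$.
\item Assume that $f$ is separable, and that $Y$ is smooth or $f$ is equidimensional, so that $f^*K_Y$ is defined. Let $H$ be a very ample divisor on $F$ and set
$$\varepsilon^{-1}=2+(K_F+4rH)\cdot H^{r-1}.$$
Then $K_X-\varepsilon f^*K_Y+A$ is semiample along $F$.
\end{enumerate}
\end{thm}

We do not settle Question~\ref{ques} in full. In general, passing from $\kappa_\sigma(X)$ to $\kappa(X)$ requires abundance for $X$. We also do not prove \eqref{eq:main} for inseparable fibrations with $\kappa_\sigma(Y)>0$, or for generic fibres without a regular minimal model.

\subsection{Previous work}
In characteristic zero, inequalities of the form \eqref{eq:main} are due to Nakayama \cite[V.4.1]{Nak04}. In characteristic $p$, the closest result is due to Ejiri \cite{Eji22}, who proved Nakayama's inequalities when the \emph{geometric} generic fibre is smooth with nef canonical divisor. He also obtained related inequalities for badly singular fibres when $Y$ has maximal Albanese dimension. Patakfalvi \cite{Pat25} proved that $K_{X/Y}$ is pseudo-effective when $X$ and $Y$ are smooth and the geometric generic fibre is integral and not uniruled. Zhang \cite{Zha19} treated threefolds in characteristic $p>5$ over a non-uniruled base of general type, when $K_X$ is relatively big. Further cases under hypotheses on the generic fibre alone are in \cite{Eji19}.

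Theorem~\ref{thm:main} allows fibres such as the cuspidal rational curves of \cite{CEKZ} over any non-uniruled base, including simply connected bases of any Kodaira dimension.

\begin{defn}\label{def:kappa}
Let $D$ be a Weil divisor on a normal projective variety $Z$ over a field. We let $\kappa_\sigma(Z,D)$ be the largest integer $j\ge0$ such that
$$\limsup_{m\to\infty}\ h^0(Z,mD+A)/m^j>0$$
for some divisor $A$, which may be taken ample. It is $-\infty$ if there is no such $j$. As is done for $\kappa$ in \cite{CEKZ}, we define $\kappa_\sigma(X)$ to be the minimum of $\kappa_\sigma(Z,K_Z)$ over all normal projective $Z$ birational to $X$. Clearly $\kappa(X)\le\kappa_\sigma(X)$. For smooth projective $X$ the minimum is attained at $Z=X$.
\end{defn}

\subsection{Description of the paper}
Suppose that the base locus of an adjoint divisor has a component $V$ dominating $Y$. Very general rational curves on $V$ lie in fibres of $f$, where the divisor is ample. Bend-and-break then gives twisted pluricanonical forms on $V$, and we use them to produce sections on $X$ that do not vanish on $V$. This is Takayama's strategy \cite{Tak08} in characteristic zero. We replace vanishing theorems by $F$-pure centres, as in \cite{Sch09,CTX15}, and iterate in the manner of Siu \cite{Siu98}. This is done in Section~\ref{sec:pos}.

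We have no control over the singularities of $V$, and the Cartier operator may lose information there at each step of the iteration. Section~\ref{sec:forms} deals with this by studying Temkin's K\"ahler seminorm \cite{Tem16} on valuations.

In Section~\ref{sec:sub}, Wronskians along the fibres give boundaries that involve $-f^*K_Y$ and have small multiplicity on $X_\eta$. Applying the result of Section~\ref{sec:pos} to these boundaries repeatedly proves Theorem~\ref{thm:pos}, and Theorem~\ref{thm:main} follows by counting sections.

In Sections~\ref{sec:forms} and~\ref{sec:pos} we assume that $k$ is uncountable.

\section{Pluricanonical forms on singular varieties}\label{sec:forms}

In this section $\LL$ is a finitely generated field over $k$ of transcendence degree $d$. A \emph{model} is a normal projective variety with function field $\LL$. A $\Q$-Cartier divisor and its pull-backs to higher models are denoted by the same letter. A $\Q$-divisor is \emph{$\Q$-effective} if it is $\Q$-linearly equivalent to an effective one.

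Let $\omega_\LL=\Omega^d_{\LL/k}$. A \emph{coordinate system} is a tuple $x=(x_1,\dots,x_d)$ in $\LL$ with $dx:=dx_1\wedge\dots\wedge dx_d\ne0$. We put $\dlog x=dx/(x_1\cdots x_d)$. For $q=p^e$, every $g\in\LL$ is uniquely a sum $\sum_Ig_I^qx^I$ over $I\in\{0,\dots,q-1\}^d$. The Cartier operator $\Car$ on $\omega_\LL$ satisfies
\begin{equation}\label{eq:cartier}
\Car^e(g\dlog x)=g_0\dlog x,\qquad
\Car^e\bigl((x_1\cdots x_d)^{q-1}x^{-I}g\,dx\bigr)=g_I\,dx.
\end{equation}
It commutes with the trace of a finite separable extension. For a Weil divisor $D$ on a model $V$, the map $\Car^e$ sends $H^0(V,K_V+qD)$ to $H^0(V,K_V+D)$.

\subsection{Weights}
A \emph{real valuation} is a valuation $v\colon\LL^*\to\mathbb R$ that is trivial on $k$. We use the topology of pointwise convergence. We call $v$ \emph{divisorial} if it is trivial or a positive multiple of $\ord_E$ for a prime divisor $E$ on a model. For $0\neq\theta\in\omega_\LL$, set
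$$\wt_v(\theta)=\sup_x\ v(\theta/\dlog x)\in\mathbb R\cup\{\infty\},$$
where $x$ runs over all coordinate systems, and set $\wt_v(0)=\infty$. This is the K\"ahler seminorm of \cite{Tem16}, written additively.

The weight is lower semicontinuous in $v$, and $\wt_v(g\theta)=v(g)+\wt_v(\theta)$. We have $\wt_v(\dlog x)\ge0$, and if $\wt_v$ is finite then $\inf_x\wt_v(\dlog x)=0$. The forms $\dlog x$ have at most simple poles, so
$$\wt_{\ord_E}(\theta)=\ord_E(\theta)+1.$$
The \emph{Gauss extension} of $v$ to $\LL(z)$ with parameter $\rho\in\mathbb R$ is given by $\sum g_iz^i\mapsto\min_i(v(g_i)+i\rho)$.

\begin{lem}\label{lem:wt}
Let $v$ be a real valuation and let $\theta\in\omega_\LL$.
\begin{enumerate}
\item $p\wt_v(\Car\theta)\ge\wt_v(\theta)$.
\item If $\tilde v$ extends $v$ to $\LL(z)$, then $\wt_{\tilde v}(\theta\wedge\dlog z)\ge\wt_v(\theta)$. Equality holds for Gauss extensions.
\item If $v(\LL^*)\cong\mathbb Z$ and $\wt_v$ is finite, then $v$ is divisorial.
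\end{enumerate}
\end{lem}

\begin{proof}
The inequality in (2) follows from the definition, so we may assume that $\wt_v$ is finite. Let $\delta=\wt_v(\dlog x)$ and $D_i=x_i\,\partial/\partial x_i$. Replacing $x_i$ by $g$ multiplies $\dlog x$ by $D_ig/g$, hence $v(D_ig)\ge v(g)-\delta$. If $g=\sum g_I^px^I$, then $g_I^px^I=\prod_i\bigl(1-(D_i-I_i)^{p-1}\bigr)g$. Therefore
\begin{equation}\label{eq:orth}
v(g_I^px^I)\ge v(g)-d(p-1)\delta.
\end{equation}
Taking $I=0$ and letting $\delta\to0$ gives (1).

If $\tilde v$ is a Gauss extension, then each $D_i$ lowers $\tilde v$ by at most $\delta$, and $z\,\partial/\partial z$ does not lower it. Taking logarithmic Jacobians gives $\wt_{\tilde v}(\dlog x\wedge\dlog z)\le d\delta$. Letting $\delta\to0$ gives (2).

In case (3) we can choose $\delta=0$. Then \eqref{eq:orth} gives $v(g)=\min_Iv(g_I^px^I)$ for all $g$. If $k_v$ is the residue field, it follows that at most $[k_v:k_v^p]$ of the $p^d$ values $v(x^I)$ lie in any one class modulo $p\,v(\LL^*)$. Hence $[k_v:k_v^p]\ge p^{d-1}$. So $k_v$ has transcendence degree at least $d-1$, and $v$ is divisorial by \cite[Lemma~2.45]{KM98}.
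\end{proof}

When log resolutions exist, the next statement can be obtained by retracting to monomial valuations (cf.\ \cite{Tem16,Can17}). We give a proof that avoids them. Step~2 uses Berkovich's contraction of the affine line \cite{Ber90}.

\begin{prop}\label{prop:approx}
Let $v$ be a real valuation and let $\theta$ be a form with $\wt_v(\theta)<\infty$. For every $\delta>0$, every neighbourhood of $v$ contains a divisorial $w$ with $\wt_w(\theta)<\wt_v(\theta)+\delta$.
\end{prop}

\begin{proof}
Call $v$ \emph{good} if $\wt_v$ is infinite or the conclusion holds. This does not depend on $\theta\ne0$.

\emph{Step 1. If $\LL/\LL_0$ is finite separable and $v_0=v|_{\LL_0}$ is good, then $v$ is good.}

We may assume that $v$ is nontrivial and that $\wt_v$, hence also $\wt_{v_0}$, is finite. Choose $\theta_0=\dlog x$ on $\LL_0$ with $\wt_{v_0}(\theta_0)<\delta$. Let $v=v_1,\dots,v_s$ be the extensions of $v_0$, with completions $\hat\LL_i$. Then $\LL$ is dense in $\LL\otimes_{\LL_0}\hat\LL_0=\prod_i\hat\LL_i$.

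Pick $z\in\hat\LL_1$ of trace $1$, and $e$ with $v_1(z)>-p^e\delta$. Approximate $(z,0,\dots,0)$ by an element of $\LL$ and divide it by its trace. We get $y\in\LL$ with $\Tr y=1$, $v_1(y)=v_1(z)$ and $v_i(y)>p^e\delta$ for $i>1$. By Lemma~\ref{lem:wt}(1), the form $\theta=\Car^e(y\theta_0)$ satisfies
$$\Tr\theta=\theta_0,\qquad \wt_{v_1}(\theta)>-\delta,\qquad\wt_{v_i}(\theta)>\delta\quad(i>1).$$

Choose a net of divisorial valuations $w_0\to v_0$ with $\wt_{w_0}(\theta_0)<\delta$. Each $w_0$ has an extension $w$ to $\LL$, necessarily divisorial, with $\wt_w(\theta)\le\wt_{w_0}(\theta_0)$. Otherwise, for a suitable $h\in\LL_0$, the form $h\theta$ would be regular along all the extensions while its trace had a simple pole.

For $g\in\LL^*$, the value $w(g)$ is bounded in terms of the values of $w_0$ on the coefficients of the minimal polynomial of $g$. Hence a subnet of the $w$ converges to an extension $v_i$ of $v_0$. Semicontinuity gives $\wt_{v_i}(\theta)\le\delta$, so $i=1$. Since $\wt_w(\theta)<\wt_v(\theta)+2\delta$ and $\delta$ is arbitrary, $v$ is good.

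\emph{Step 2. Induction on $d$.}

The case $d=0$ is trivial. By Step~1 we may assume that $\LL=\LL_1(x)$ with $x$ transcendental over $\LL_1$. Gauss extensions of valuations of $\LL_1$ are good. This follows from induction and Lemma~\ref{lem:wt}(2), because Gauss extensions of a divisorial valuation are divisorial for a dense set of parameters.

Let $v$ be arbitrary, and let $S\subset\LL_1[x]$ be a finite set of nonzero polynomials containing $x$. It suffices to find a good $v'$ that agrees with $v$ on $S$ and satisfies $\wt_{v'}(\theta_1\wedge dx)\le\wt_v(\theta_1\wedge dx)$, where $0\ne\theta_1\in\omega_{\LL_1}$.

Extend $v$ to $\bar\LL_1(x)$. Among the roots of the members of $S$, choose $c$ maximising $\rho=v(x-c)$. Define
$$v'\Bigl(\sum a_i(x-c)^i\Bigr)=\min_i\,(v(a_i)+i\rho),\qquad a_i\in\bar\LL_1.$$
Then $v'(x-b)=\min\{v(x-b),\rho\}$ for all $b\in\bar\LL_1$, so $v'=v$ on $S$. The same formula shows that $v'(g(x))=\tilde v(g(x+z))$, where $\tilde v$ is the Gauss extension of $v$ to $\LL(z)$ with parameter $\rho$. We have $d(x+z)\wedge dz=dx\wedge dz$. Applying Lemma~\ref{lem:wt}(2) to the subfields $\LL_1(x+z)$ and $\LL$ of $\LL(z)$ gives
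$$\wt_{v'}(\theta_1\wedge dx)\le\wt_{\tilde v}(\theta_1\wedge dx\wedge\dlog z)=\wt_v(\theta_1\wedge dx).$$
Finally, choose $h\in\LL_1[x]$ with $h(c)=0$ and $dh/dx\ne0$. Then $v'(h-b)=\min\{v'(h),v(b)\}$ for $b\in\bar\LL_1$, so $v'$ restricts to a Gauss extension on $\LL_1(h)$. By Step~1, $v'$ is good.
\end{proof}

\subsection{Admissible divisors}

\begin{defn}
A $\Q$-Cartier divisor $T$ on a model $W$ is \emph{admissible} if there are $m>0$ with $mT$ Cartier and $0\ne s\in\omega_\LL^{\otimes m}$ with the following property. Every point of $W$ has a neighbourhood with a coordinate system $x$ of regular functions on which
$$\dv\bigl(s/(dx)^m\bigr)+mT\ge0.$$
\end{defn}

Admissibility is preserved by adding a $\Q$-effective $\Q$-Cartier divisor. For smooth $W$ it just says that $K_W+T$ is $\Q$-effective.

\begin{prop}\label{prop:adm}
Let $P$ be a $\Q$-Cartier divisor on a model $V$. Assume that $K_{V'}+P$ is $\Q$-effective for every model $V'\to V$. Then for every ample $\Q$-divisor $H$ on $V$, the divisor $P+H$ is admissible on some model $W\to V$.
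\end{prop}

\begin{proof}
\emph{Step 1. One form for all models.}
Choose a coordinate system $x$ and an effective ample Cartier divisor $H_0$ on $V$ with $x_i\in H^0(V,H_0)$. Fix $n\geq2$ such that $(n-1)P$ is Cartier. On a model $V'\to V$, the divisor $G=(n-1)(K_{V'}+P)+H_0$ is the sum of an ample and a $\Q$-effective divisor. So $K_{V'}+qG$ has a nonzero section $\theta$ for $q=p^e\gg0$. By \eqref{eq:cartier}, some $\Car^e(x^I\theta)$ is nonzero. It is a section of
$$K_{V'}+G+dH_0=n(K_{V'}+P_1),\qquad nP_1:=(n-1)P+(d+1)H_0.$$
The spaces $H^0(V',n(K_{V'}+P_1))\subset\omega_\LL^{\otimes n}$ are finite dimensional and decrease as $V'$ grows. Hence they have a common nonzero element $s$.

Extend the weight to $\omega_\LL^{\otimes n}$ by $\wt_v(g\theta^n)=v(g)+n\wt_v(\theta)$. The function $v\mapsto v(P_1)$ is continuous, because $nP_1$ is a difference of very ample divisors. Proposition~\ref{prop:approx} therefore gives
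\begin{equation}\label{eq:allv}
\wt_v(s)+v(nP_1)\ge0\quad\text{for every real valuation }v.
\end{equation}

\emph{Step 2. Coordinates in a valuation ring.}
Let $S$ be an effective Cartier divisor whose support contains the singular locus of $V$, and fix $N\ge1$. Let $R\supset k$ be a valuation ring of $\LL$, of any rank. At its centre on $V$, let $t$ be an equation of $S$, and let $s'$ be $s$ times an equation of $nP_1$. We claim that there is a coordinate system $x$ with
\begin{equation}\label{eq:valring}
x_1,\dots,x_d\in R,\qquad t\cdot\bigl(s'/(dx)^n\bigr)^N\in R.
\end{equation}

If $t$ is a unit of $R$, the centre is a smooth point and \'etale coordinates work. Assume that it is not.

Suppose first that $R[1/t]\ne\LL$. The centre of $R[1/t]$ is then a smooth point $z$ other than the generic point. Choose \'etale coordinates at $z$ with $x_1\in\m_z$. The $x_i$ and $s'/(dx)^n$ lie in $R[1/t]$, and $x_1/t^j\in R$ for all $j$. Multiplying $x_2,\dots,x_d$ by $t^{pa}$ and $x_1$ by $t^{-pb}$, with $b\gg a\gg0$, gives \eqref{eq:valring}.

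Suppose now that $R[1/t]=\LL$. The localisation of $R$ at $\sqrt{tR}$ is the ring of a real valuation $u$ with $u(t)>0$, and $R$ contains every element of positive $u$-value. It is enough to find $x_i\in R$ with $u(s'/(dx)^n)>-u(t)/N$. There are three cases.
\begin{itemize}
\item If $u$ is divisorial, take a uniformiser $x_1$ and lifts $x_2,\dots,x_d$ of a separating transcendence basis of the residue field. Invert those lifts which are not in $R$. Then $u(s'/(dx)^n)\ge0$ by the choice of $s$.
\item If $u(\LL^*)$ is dense, \eqref{eq:allv} gives $x$ with $u(s'/(\dlog x)^n)>-u(t)/N$. Multiplying the $x_i$ by $p$-th powers does not change $\dlog x$. In this way we make all $u(x_i)$ positive and as small as needed.
\item Otherwise $\wt_u$ is infinite by Lemma~\ref{lem:wt}(3). We can then make $u(s'/(\dlog x)^n)$ arbitrarily large, and use $p$-th powers to keep the $u(x_i)$ positive and bounded.
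\end{itemize}

\emph{Step 3. Conclusion.}
For fixed $x$ and a fixed chart of $V$, conditions \eqref{eq:valring} define an open subset of the Riemann--Zariski space of $\LL$. By quasi-compactness, finitely many of these subsets cover it. Choose $W\to V$ on which the finitely many functions involved are morphisms to $\mathbb P^1$. Such a function lies in $R$ exactly when it is regular at the centre of $R$ on $W$. Hence $s^N$ shows that $P_1+S/(nN)$ is admissible on $W$. Choosing first $n$ and then $N$ large makes $P+H-P_1-S/(nN)$ ample on $V$.
\end{proof}

\subsection{Rational curves}
The following is the argument of Miyaoka and Mori \cite{MM86}, with N\'eron's smoothening \cite[Chapter~3]{BLR90} used to handle the singularities.

\begin{prop}\label{prop:mm}
Let $M$ be a nef $\Q$-Cartier divisor on a model $V$ of dimension $d\geq1$. Assume that $M\cdot\Gamma\ge2d$ for every rational curve $\Gamma$ not contained in a fixed countable union $Z$ of proper closed subsets. Then for every ample $\Q$-divisor $H$ on $V$, the divisor $M+H$ is admissible on some model $W\to V$.
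\end{prop}

\begin{proof}
The hypothesis passes to higher models, on which $H$ remains big. By Proposition~\ref{prop:adm}, it suffices to show that $K_V+M+2H$ is $\Q$-effective for every ample $H$.

Let $\pi\colon V_1\to V$ be a model, isomorphic to $V$ over the smooth locus, on which $\pi^*\Omega^d_V/\mathrm{torsion}=\OO(\hat K)$ and $\mathrm{Fitt}_d(\Omega_V)\OO_{V_1}=\OO(-J)$ are invertible. Put $K^+=\hat K+dJ$, so that $\pi_*K^+=K_V$. If the claim fails, then $K^++M+H$ is not pseudo-effective.

The pseudo-effective cone is dual to the cone of movable curves \cite{BDPP}, \cite[Theorem~2.22]{FL17}. So there is a smooth projective curve $B$ of some genus $g$, with a map $\nu\colon B\to V$ through a very general point, such that
$$a:=-K^+\cdot B>(M+H)\cdot B.$$

Let $\mathcal V$ be the blow-up of $B\times V$ along the finite subscheme $J|_B$ of the graph of $\nu$. We claim that $\mathcal V\to B$ is smooth along the strict transform of the graph, with relative tangent bundle of degree $a$.

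Work at a point of $B$ with uniformiser $\varpi$, where $J|_B$ has multiplicity $j$. Then $j$ is the length of the torsion of $\nu^*\Omega_V$. Embed $B\times V$ locally in an affine space over $B$, with the graph as the zero section. By the theory of elementary divisors, there are linear coordinates $(y,z_1,\dots,z_d)$ such that the ideal contains, for each $y_i$, an element
$$\varpi^{j_i}y_i+(\text{terms of degree at least }2),\qquad\textstyle\sum j_i=j.$$
Substitute $(y,z)=\varpi^j(y',z')$ and divide by $\varpi^{j+j_i}$. The resulting equations are integral, with linear parts $y_i'$. So $\mathcal V$ is smooth along the section, with relative coordinates $z'$. The relative tangent bundle is thus $(\nu^*\Omega_V)^\vee(-J|_B)$, which has degree $a$.

Now base change by a Frobenius morphism of degree $q\gg0$, and choose $b=\lfloor qa/d\rfloor-g$ points whose images lie outside $Z$. The deformations of the section that fix these points have dimension at least $qa+d(1-g)-db\ge1$. Bend-and-break \cite[Proposition~3.5]{Deb01} gives a rational curve $\Gamma\subset V$ through one of their images with
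$$(M+H)\cdot\Gamma\le 2q\,\bigl((M+H)\cdot B\bigr)/b<2d.$$
This is a contradiction.
\end{proof}

\section{Adjoint divisors over a non-uniruled base}\label{sec:pos}

In this section we first lift sections from an $F$-pure centre, and then apply this to base loci.

\subsection{Lifting sections}\label{sec:lift}
Let $X$ be a normal projective variety. Let $V\subset X$ be a subvariety of dimension $d\ge1$, possibly $X$ itself, whose generic point $\xi$ is a regular point of $X$. Let $\m\subset\OO_{X,\xi}$ be the maximal ideal.

For a Weil divisor $G$ whose support avoids $\xi$, let $R(G)$ be the image of $H^0(X,G)\subset\OO_{X,\xi}$ in $k(V)$. If $R(G)\ne0$, it generates an invertible sheaf $\OO(\Mov(G))$ on a high enough model of $k(V)$. Every divisor is linearly equivalent to one avoiding $\xi$, so $\Mov(G)$ is defined up to linear equivalence whenever $\xi$ is not a base point of $|G|$.

For a $\Q$-Cartier divisor $P$ on a model of $k(V)$ and a $\Q$-divisor $G$ on $X$, we write
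$$P\preceq G\quad\text{if }\Mov(nG)-nP\text{ is $\Q$-effective for some }n>0.$$
This relation depends only on $\Q$-linear equivalence classes. It is preserved by sums and positive rational multiples. If $A$ is ample, then $0\preceq A$, and any given $P$ satisfies $P\preceq nA$ for $n\gg0$.

Fix an effective $\Q$-divisor $\Theta$ and a power $q_0=p^{e_0}>1$. We assume that $(q_0-1)\Theta$ is integral and that its equation $b$ at $\xi$ satisfies
\begin{equation}\label{eq:centre}
b\notin\m^{[q_0]},\qquad b\,\m\subset\m^{[q_0]}.
\end{equation}
Thus $V$ is an $F$-pure centre of $(X,\Theta)$ in the sense of \cite{Sch09}.

\begin{lem}\label{lem:step}
Let $W$ be a model of $k(V)$, with an admissible divisor $T$ and a very ample divisor $H$. Let $P$ be a $\Q$-Cartier divisor on $W$ such that $P-dH$ is ample. Let $D$ be a Weil divisor on $X$ with
$$P\preceq D-K_X-\Theta-A$$
for some ample $\Q$-divisor $A$. Then $\xi$ is not a base point of $|D|$, and $\Mov(D)-(P-T-\delta H)$ is $\Q$-effective for every rational $\delta>0$.
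\end{lem}

\begin{proof}
Move $D$ and $A$ away from $\xi$. Write $K_X=\dv(\omega)$, where $\omega$ generates $\omega_X$ at $\xi$. The support of
$$N=D-K_X-\Theta+\dv(b)/(q_0-1)$$
avoids $\xi$. Put $\psi(g)=\Car^{e_0}(bg\,\omega)/\omega$. By \eqref{eq:centre} and Fedder's lemma \cite[Lemma~1.6]{Fed83}, $\psi$ maps $\OO_{X,\xi}$ onto itself and $\m$ into $\m$. So it induces a surjective $q_0^{-1}$-linear map $\bar\psi$ on $k(V)$. For $q=q_0^l=p^e$ we have
\begin{equation}\label{eq:psi}
\bar\psi^{\,l}\bigl(R((q-1)N+D)\bigr)\subset R(D).
\end{equation}

Fix a sufficiently divisible $n$, and write $q-1=an+a'$ with $0\le a'<n$. We claim that for $q\gg0$ there is $c_q\in k(V)^*$ with
\begin{equation}\label{eq:input}
c_qH^0(W,anP)\subset R((q-1)N+D).
\end{equation}
Let $U=R(n(N-A))$ and $M=\Mov(n(N-A))$. Up to a factor in $k(V)^*$, the space $H^0(anP)$ lies in $H^0(aM)$. Since $U$ generates $\OO(M)$, there is $a_0$ with $H^0(aM)=U^{a-a_0}H^0(a_0M)$ for $a\ge a_0$. The divisor
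$$G_q=(q-1)N+D-(a-a_0)n(N-A)$$
is $anA$ plus one of finitely many Weil divisors. As $A$ is ample, $R(G_q)$ contains a nonzero multiple of the fixed space $H^0(a_0M)$ for $q\gg0$. This proves \eqref{eq:input}.

Fix $0\ne\theta\in\omega_{k(V)}$. Every nonzero $q^{-1}$-linear map on $k(V)$ has the form $g\mapsto\Car^e(\beta g\theta)/\theta$ with $\beta\neq0$. By \eqref{eq:psi} and \eqref{eq:input}, one such map sends $H^0(W,anP)$ into $R(D)$. For $q\gg0$, Serre vanishing gives $H^i(W,anP-iqH)=0$ for $i>0$. So $\Fr^e_*\OO_W(anP)$ is $0$-regular, hence globally generated. Consequently a subspace of $R(D)$ generates the fractional ideal
$$\mathcal J=\Car^e\bigl(\beta\theta\,\OO_W(anP)\bigr)/\theta.$$

Let $s=\sigma\theta^m$ exhibit the admissibility of $T$. Let $v$ be a divisorial valuation. At its centre on $W$, take $x$ as in the definition of admissibility and a generator $u$ of $\OO_W(anP)$. Write $\beta u\theta=h\,dx$ and $h=\sum h_I^qx^I$. By \eqref{eq:cartier}, each $h_I\,dx/\theta$ lies in $\mathcal J$. Since $v(x_i)\ge0$, we have $\min_Iv(h_I)\le v(h)/q$. Therefore
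\begin{align*}
-v(\mathcal J)&\ge\tfrac{an}q\,v(P)-\tfrac1q\,v(\beta)+\bigl(1-\tfrac1q\bigr)v(\theta/dx)\\
&\ge\tfrac{an}q\,v(P)-\tfrac1q\,v(\beta)-\bigl(1-\tfrac1q\bigr)\bigl(v(T)+\tfrac1m v(\sigma)\bigr).
\end{align*}
So $\Mov(D)-\frac{an}qP+(1-\frac1q)T$ is $\Q$-effective. The lemma follows by taking $q$ large.
\end{proof}

\begin{prop}\label{prop:lift}
Let $D$ be a Weil divisor with $D\sim_\Q K_X+\Theta+N+A$, where $A$ is ample. Assume that $M\preceq N$ for a divisor $M$ on a model of $k(V)$ that satisfies the hypothesis of Proposition~\ref{prop:mm}. Then for some $j>0$, the map given by $|jD|$ is defined at $\xi$ and is generically finite on $V$.
\end{prop}

\begin{proof}
On the model carrying $M$, choose an ample $\Q$-divisor $H_0$ with $2H_0\preceq A/2$. By Proposition~\ref{prop:mm}, the nef divisor $T=M+H_0$ is admissible on some model $W$. Choose $H$ very ample on $W$, and a rational $\delta>0$ such that $H_0-2\delta H$ is $\Q$-effective. Then $T+2\delta H\preceq N+A/2$.

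Let $G$ be a Weil divisor on $X$ and let $\lambda\ge d$ be rational. Applying Lemma~\ref{lem:step} to $G+D$ and $P=(\lambda+2\delta)H+T$ gives
\begin{equation}\label{eq:induct}
\lambda H\preceq G+A/4\ \Longrightarrow\ \Mov(G+D)-(\lambda+\delta)H\text{ is $\Q$-effective}.
\end{equation}
Choose an ample Cartier divisor $G_0$ with $dH\preceq G_0$. By induction, $(d+i\delta)H\preceq G_0+iD$ for all $i\geq0$.

Fix an integer $j\ge d/\delta$. Multiplying the last relation by $j/i$ with $i\gg0$, we get $j\delta H\preceq jD+A/4$. One more application of \eqref{eq:induct} shows that $\Mov((j+1)D)$ is big.
\end{proof}

\subsection{Base loci do not dominate the base}

\begin{thm}\label{thm:adjoint}
Let $f\colon X\to Y$ be a fibration such that $Y$ is not uniruled and $F=X_\eta$ is regular. Let $B$ be a $\Q$-divisor on $X$. Assume that for every $\xi\in F$ there is an effective $\Delta\sim_\Q B$ with $\mult_\xi\Delta<1$. Let $A$ be an ample $\Q$-divisor such that $L=K_X+B+A$ is ample on $F$. Then $L$ is semiample along $F$.
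\end{thm}

\begin{proof}
We may assume that $\dim Y>0$. For $t\in\Q$, let $L_t=L+tA$, and let $\Sigma_t\subset F$ be the intersection of $F$ with the stable base locus of $L_t$. These closed sets decrease as $t$ increases. They are empty for $t\gg0$, because $X$ is regular along $F$. Let $c=\inf\{t\mid\Sigma_t=\emptyset\}$, and suppose for a contradiction that $c\ge0$.

By Noetherianity, there is a rational $t<c$ such that $\Sigma_{t'}=\Sigma_t\ne\emptyset$ for all $t'\in[t,c)$. Let $\xi$ be a generic point of $\Sigma_t$ and let $V$ be its closure in $X$. Then $V$ dominates $Y$.

\emph{Step 1. We make $V$ an $F$-pure centre.}
Choose $\Delta$ for $\xi$. Assume first that $V\ne X$. For sufficiently divisible $m$, the base ideal $\mathfrak b$ of $|mL_t|$ at $\xi$ satisfies $\m^{n_0}\subset\mathfrak b\subset\m$ for some $n_0$. Choose an ample Cartier divisor $H_X$ such that $\mathcal I_V(H_X)$ is globally generated.

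For $q_0=p^{e_0}\gg0$, the divisor $\lceil(q_0-1)\Delta\rceil$ has multiplicity less than $q_0$ at $\xi$, so its equation is not in $\m^{[q_0]}$. Add to it as many members of $|mL_t|$ as possible while keeping the equation outside $\m^{[q_0]}$. Then do the same with members of $|H_X|$ that contain $V$. Fewer than $n_0$ of the latter can be added.

Call the resulting divisor $(q_0-1)\Theta$. If $V=X$, simply take $(q_0-1)\Theta=\lceil(q_0-1)\Delta\rceil$. In both cases \eqref{eq:centre} holds, and
$$\Theta\sim_\Q B+\lambda L_t+Z,\qquad\lambda\ge0.$$
Here $Z$ is supported on a fixed divisor, and its coefficients tend to $0$ as $q_0\to\infty$. Fix $q_0$ so large that $\xi$ is not in the stable base locus of $A/4-Z$.

\emph{Step 2. We lift sections from $V$.}
Choose integers $\mu\gg0$ and $\nu$ such that $\mu L$ and $\nu A$ are integral and $0\le\mu c-\nu<1/4$. This is possible whether or not $c$ is rational. Put
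$$D=\mu L+\nu A=\mu L_{\nu/\mu},\qquad\mu'=\mu-1-\lambda.$$
As $\mu$ is large, $t<\nu/\mu\le c$, and $\mu'L\cdot\Gamma\ge2\dim X$ for every curve $\Gamma$ in a fibre over a suitable dense open subset of $Y$. For rational $t_1>c$ we have
$$D\sim_\Q K_X+\Theta+\mu'L_{t_1}+(A/4-Z)+\gamma A,$$
where
$$\gamma=\tfrac34+(\nu-\mu c)+c+\lambda(c-t)-\mu'(t_1-c).$$
Take $t_1$ so close to $c$ that $\gamma>0$.

Since $\Sigma_{t_1}=\emptyset$, a multiple $m_1\mu'L_{t_1}$ is base point free over a dense open subset of $Y$. The nef divisor $M=\Mov(m_1\mu'L_{t_1})/m_1$ agrees there with the pull-back of $\mu'L_{t_1}$, and $M\preceq\mu'L_{t_1}+(A/4-Z)$.

The rational curves on $Y$ lie in a countable union of proper closed subsets. Hence a rational curve through a very general point of $V$ lies in a general fibre of $f$. So $M$ satisfies the hypothesis of Proposition~\ref{prop:mm}. By Proposition~\ref{prop:lift}, for sufficiently divisible $j$ the map $\varphi$ given by $|jD|$ is defined at $\xi$ and is generically finite on $V$.

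\emph{Step 3. We reach a contradiction.}
If $V\ne X$, then $|jD|$ has a subsystem whose base locus near $\xi$ is $V$, because $D-\mu L_t$ is ample. So in all cases $\xi$ is isolated in its fibre under $\varphi$.

Let $X_1$ be the normalised graph of $\varphi$, and let $g\colon X_1\to X_2$ be the connected part of its Stein factorisation. By Zariski's main theorem, $g$ is an isomorphism over a neighbourhood of $g(\xi)$. The moving part of $|jD|$ is $g^*A_2$ with $A_2$ ample.

Take an effective ample Cartier divisor $A_0$ on $X$ avoiding $\xi$. The image in $X_2$ of its pull-back avoids $g(\xi)$. So for $i\gg0$, some member of $|iA_2|$ contains that image scheme-theoretically and avoids $g(\xi)$. Thus $\xi$ is not a base point of $|ijD-A_0|$. It follows that $\xi\notin\Sigma_{t'}$ for some $t'<c$, a contradiction.
\end{proof}

\section{Subadditivity}\label{sec:sub}

In this section we bring in the canonical divisor of the base and prove the results of the Introduction. We may assume that $\dim Y>0$. Until the proof of Theorem~\ref{thm:main}, the fibration $f$ is as in Theorem~\ref{thm:pos}.

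\subsection{Wronskians}

\begin{lem}\label{lem:span}
Let $N$ and $G$ be Weil divisors on $X$. Assume that $N-A$ is semiample along $F$ for some ample $\Q$-divisor $A$. Then for $l\gg0$, the space $H^0(X,lN+G)$ spans $H^0(F,lN+G)$ over $k(Y)$.
\end{lem}

\begin{proof}
Choose $j$ such that $jA$ is Cartier and, for $M=j(N-A)$, the space $U=H^0(X,M)$ generates $\OO_F(M)$. Write $lN+G=aM+G_a$, where $a=\lfloor l/j\rfloor$ and $G_a$ is $ajA$ plus one of finitely many divisors.

For $a\gg0$, the sheaf $f_*\OO_X(G_a)$ is globally generated. Also $H^i(F,G_a+bM)=0$ for $i>0$ and $b\ge-\dim U$, by Fujita vanishing \cite{Fuj83}. The Koszul complex of $U$ then shows that
$$U\otimes H^0(F,G_a+bM)\to H^0(F,G_a+(b+1)M)$$
is surjective for all $b\ge0$.
\end{proof}

\begin{lem}\label{lem:wronski}
In the situation of Theorem~\ref{thm:pos}(2), put $\mu=(K_F+4rH)\cdot H^{r-1}$ and $K_{X/Y}=K_X-f^*K_Y$. Let $L$ be a $\Q$-divisor such that $L-A$ is semiample along $F$ for some ample $A$. Let $s>0$ be a rational number such that $L|_F-2rsH$ is ample. Then for every $\xi\in F$ there is an effective $\Gamma\sim_\Q L+sK_{X/Y}$ with $\mult_\xi\Gamma\le\mu s$.
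\end{lem}

\begin{proof}
Let $n=\dim X$, $m=\dim Y$ and $q=p^e$. We work on the open set of smooth points of $X$ that map to smooth points of $Y$. Its complement has codimension at least two.

For a Weil divisor $D$, the determinants of $\Fr^e_*\OO_X(D)$ and $\Fr^e_*\OO_X$ differ by $q^{n-1}D$. Together with the duality $(\Fr^e_*\OO_X)^\vee\cong\Fr^e_*\omega_X^{1-q}$, this gives
$$\det\Fr^e_*\OO_X(D)\sim_\Q q^{n-1}\bigl(D+\tfrac{q-1}2K_X\bigr).$$
A tuple $\mathbf g$ of $q^r$ sections of $D$ defines a map of bundles of rank $q^n$,
$$(f^*\Fr^e_*\OO_Y)^{\oplus q^r}\longrightarrow\Fr^e_*\OO_X(D).$$
If its determinant is nonzero, it vanishes on an effective divisor
\begin{equation}\label{eq:wronski}
\Gamma(\mathbf g)\sim_\Q q^{n-1}\bigl(D+\tfrac{q-1}2K_{X/Y}\bigr).
\end{equation}
In the same way, a tuple in $H^0(F,D)$ gives an effective divisor on $F$.

Since $f$ is separable, there are $h_0,\dots,h_r\in H^0(F,H)$ such that the $x_i=h_i/h_0$ form a separating transcendence basis of $k(X)/k(Y)$. The monomials $x^I$ with $0\le I_i<q$ are a basis of $k(X)$ over
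$$E=k(Y)\cdot k(X)^q=k(Y)\otimes_{k(Y)^q}k(X)^q.$$
Let $w(\mathbf g)\in E$ be the determinant of $\mathbf g$ in this basis. It is $k(Y)$-multilinear in $\mathbf g$. Its norm to $k(X)^q$ is $w(\mathbf g)^{q^m}$, so
\begin{equation}\label{eq:multilinear}
\Gamma(\mathbf g)=q^{m-1}\dv w(\mathbf g)+(\text{a divisor independent of }\mathbf g).
\end{equation}

Fix a sufficiently divisible $l_0$. Let $l$ be the largest multiple of $l_0$ with $2sl\le q-1$, and take $D=lL$. For $q\gg0$, the divisor $D|_F-rqH$ has a section $u$ that does not vanish at $\xi$. For the tuple $\mathbf g_0=(uh_0^{rq}x^I)_I$ on $F$ we have
$$\Gamma(\mathbf g_0)=q^{n-1}\{u=0\}+\Gamma_0,\qquad 0\le\Gamma_0\sim_\Q q^{n-1}\bigl(rqH+\tfrac{q-1}2K_F\bigr).$$
A general linear projection makes $\Gamma_0$ finite and flat over $\mathbb P^{r-1}_{k(Y)}$, of degree $\Gamma_0\cdot H^{r-1}$. Hence
$$\mult_\xi\Gamma(\mathbf g_0)\le\Gamma_0\cdot H^{r-1}\le q^{n-1}\tfrac{q-1}2\,\mu.$$

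By Lemma~\ref{lem:span} and multilinearity, $w(\mathbf g_0)$ is a $k(Y)$-linear combination of elements $w(\mathbf g)$ with $\mathbf g$ in $H^0(X,D)$. The order at $\xi$ is a valuation that is trivial on $k(Y)$. By \eqref{eq:multilinear}, one of these $\mathbf g$ has $w(\mathbf g)\neq0$ and $\mult_\xi\Gamma(\mathbf g)\le\mult_\xi\Gamma(\mathbf g_0)$. By \eqref{eq:wronski}, the divisor
$$\frac{2s}{q^{n-1}(q-1)}\,\Gamma(\mathbf g)\sim_\Q\frac{2sl}{q-1}L+sK_{X/Y}$$
has multiplicity at most $\mu s$ at $\xi$. It remains to add an effective representative of $(1-\frac{2sl}{q-1})L$ that avoids $\xi$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
The hypotheses and conclusions are unaffected by an algebraically closed extension of $k$, so we may assume that $k$ is uncountable. Part (1) is Theorem~\ref{thm:adjoint} with $B=0$.

For (2), put $K'=K_X-\varepsilon f^*K_Y$. With $\mu$ as in Lemma~\ref{lem:wronski}, we have
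$$(\mu+2)K'=(\mu+1)K_X+K_{X/Y}.$$
Fix a rational $s>0$ such that $A|_F-2rsH$ is ample. Let $\mathcal T$ be the set of rational $t\ge0$ such that $tK'+A+A'$ is semiample along $F$ for every ample $\Q$-divisor $A'$. Clearly $0\in\mathcal T$.

Let $t\in\mathcal T$ and let $A'$ be ample. Since $K_F$ is nef, Lemma~\ref{lem:wronski} applies to $L=tK'+A+A'$ with the same $s$. Therefore
$$B=\frac{L+sK_{X/Y}}{(\mu+1)s}$$
satisfies the hypothesis of Theorem~\ref{thm:adjoint}, and $K_X+B$ is ample on $F$. It follows that
$$(\mu+1)s(K_X+B)+A'=\bigl(t+(\mu+2)s\bigr)K'+A+2A'$$
is semiample along $F$. So $t+(\mu+2)s\in\mathcal T$, and $\mathcal T$ is unbounded. Taking $t\in\mathcal T$ with $t\ge2$ and $A'=(t-1)A$ proves (2).
\end{proof}

The final count is modelled on \cite{Nak04,Eji22}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\dim X>\dim Y>0$. Let $F$ be a regular minimal model of $X_\eta$, and let $Z$ be any normal projective variety birational to $X$. We must bound $\kappa_\sigma(Z,K_Z)$ from below.

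Replace $X$ by a normal projective model over $Y$ with generic fibre $F$. Only finitely many prime divisors of $Z$ are exceptional over $X$. We extract those that do not dominate $Y$ by blow-ups away from $F$ \cite[Lemma~2.45]{KM98}. After flattening \cite{RG71} and normalising, we may also assume that $f$ is equidimensional. Every prime divisor of $Z$ now has its centre at a smooth point of $X$. Hence $\kappa_\sigma(Z,K_Z)\ge\kappa_\sigma(X,K_X)$.

Assume that $f$ is separable. Put $a=\varepsilon^{-1}\in\mathbb Z$, $D=aK_X-f^*K_Y$ and $\nu=\kappa_\sigma(F,K_F)$. Let $\mathcal B$ be the kernel of the surjection $\Car\colon\Fr_*(\omega_X|_F)\to\omega_X|_F$. By Fujita vanishing, a sufficiently ample Cartier divisor $A$ on $X$ satisfies
$$H^i(F,\mathcal B(A+N))=H^i(F,A+N)=0$$
for all $i>0$ and all nef Cartier divisors $N$ on $F$. In particular $h^0(F,lK_F+A)$ is a polynomial in $l\ge0$. Enlarging $A$, we may assume that it has degree $\nu$.

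Let $N_j=jD+A$ for $j\ge1$. The vanishing for $\mathcal B$ shows that
$$\Car^e\colon H^0(F,K_X+qN_j)\to H^0(F,K_X+N_j)$$
is surjective for all $q=p^e$. By Theorem~\ref{thm:pos} and Lemma~\ref{lem:span}, for $q\gg0$ the source is spanned over $k(Y)$ by sections $\theta$ defined on $X$.

Let $y=(y_1,\dots,y_m)$ be a coordinate system on $Y$. Let $H_Y$ be an effective Cartier divisor with $y_i\in H^0(Y,H_Y)$. The monomials $y^J$ with $0\le J_i<q$ span $k(Y)$ over $k(Y)^q$. So the target is spanned over $k(Y)$ by the sections
$$\Car^e(y^J\theta)\in H^0(X,K_X+N_j+mf^*H_Y).$$
For $j\gg0$, at least $cj^\nu$ of these are linearly independent over $k(Y)$, where $c>0$ does not depend on $j$. Multiplying them by sections from $Y$, we obtain
$$h^0\bigl(X,(aj+1)K_X+A+f^*(mH_Y+A_Y)\bigr)\ge cj^\nu\,h^0(Y,jK_Y+A_Y)$$
for any ample Cartier divisor $A_Y$ on $Y$. Hence
$$\kappa_\sigma(X,K_X)\ge\nu+\kappa_\sigma(Y,K_Y)\ge\kappa_\sigma(X_\eta)+\kappa_\sigma(Y).$$

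If $f$ is not assumed to be separable, the same argument with $D=K_X$ and Theorem~\ref{thm:pos}(1) gives $\kappa_\sigma(X,K_X)\ge\nu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume that $\kappa_\sigma(X_\eta)\ge0$. If $X_\eta$ is a curve, it is then its own regular minimal model. If it is a surface, it has one by resolution of singularities and the minimal model program for surfaces over a field \cite{Tan18}. So \eqref{eq:main} holds, and in particular
$$\kappa_\sigma(X)\ge\kappa(Y)+\kappa(X_\eta).$$
This gives (1). In case (2) we get $\kappa_\sigma(X)=\dim X$, so the canonical divisor of every normal projective model is big.

In case (3) we may assume that the right-hand side is non-negative. A resolution of $X$ \cite{CP09} then has pseudo-effective canonical divisor. It has a minimal model by \cite{HX15}, whose canonical divisor is semiample by \cite[Theorem~1.1]{BWX26}. So (1) applies.
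\end{proof}

\begin{rem}\label{rem:sharp}
(1) The hypothesis on $Y$ cannot be dropped. Let $X^{(n)}$ be the fibre powers of \cite[\S3.2]{CEKZ}. Then $\kappa_\sigma(X^{(1)})\ge0$. For $n\gg0$, the variety $X^{(n)}$ is birationally fibred in Fano varieties, so $\kappa_\sigma(X^{(n)})=-\infty$. Hence one of the separable fibrations $X^{(n+1)}\to X^{(n)}$ violates \eqref{eq:main}, although its generic fibre is a regular curve with nef canonical divisor.

(2) One cannot take $\varepsilon=1$ in Theorem~\ref{thm:pos}. For the quasi-elliptic Raynaud surfaces $S\to C$ of \cite[\S2.2]{CEKZ}, the curve $C$ has genus at least two, while $-K_{S/C}$ is the pull-back of an ample divisor.
\end{rem}

\end{document}
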